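\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Einstein-Vlasov black holes with large data]{The convergence to the Schwarzschild metric of spherically symmetric Einstein-Vlasov black holes with large initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every spherically symmetric black hole of the Einstein-Vlasov system, arising from compactly supported data of any size, converges to a Schwarzschild metric in a region which contains the event horizon and the photon sphere. Let $M$ be the final mass of the black hole and $L$ the largest angular momentum of the particles. If $L^2\le 12M^2$, the convergence holds in the entire exterior. Otherwise it holds up to the radius of the unstable circular orbit of angular momentum $L$, and this radius is optimal. As a consequence, no Cauchy horizon emanates from timelike infinity, which was known when the atmosphere of the black hole is light. We first show a Morawetz type estimate for the Einstein equations, valid for any matter with non-negative radial pressure satisfying the dominant energy condition. For all such matter we then obtain convergence in $r<5M/2$, and we answer two questions of Dafermos on the final radius of the event horizon and on the endpoint of the apparent horizon.
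\end{abstract}

\maketitle

\section{Introduction}

\subsection{General introduction}

We study the late time behaviour of spherically symmetric black holes surrounded by a self-gravitating collisionless gas. A black hole is expected to settle down to a stationary state. For a spherically symmetric massless scalar field this was proved by Christodoulou \cite{C}, and decay rates were obtained by Dafermos and Rodnianski \cite{DRo1}. A gas is different, because part of it can orbit the black hole forever. Static shells around a black hole were constructed by Rein \cite{R} and Jabiri \cite{J}, and for massless particles by Andr\'easson \cite{A2}. A general atmosphere may be much heavier than the black hole, and it is not known to approach any limit. The problem is to decide whether the black hole settles down nevertheless, and in which region. We solve this problem for data of any size.

The causal structure of the exterior is known from the work of Dafermos \cite{D} and of Dafermos and Rendall \cite{DR1}. If there is a black hole, then null infinity is complete, and the final radius $r_+$ of the event horizon is at most twice the final Bondi mass $M_f$. Two questions are left open at the end of \cite{D}. Is $r_+$ equal to twice the final Hawking mass of the event horizon? Does the apparent horizon end at timelike infinity? For collisionless matter, Dafermos and Rendall \cite{DR2} answered the second question, and excluded a Cauchy horizon emanating from timelike infinity, assuming a red-shift condition on the event horizon. They verified this condition when $2M_f/r_+$ is below a universal constant $\delta_0>1$. For general matter, Williams \cite{W1} obtained a positive answer to the second question from bounds assumed near timelike infinity. She also showed that the dominant energy condition alone is not enough \cite{W2}.

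Convergence to the Schwarzschild metric was proved by Andr\'easson, Kunze and Rein \cite{AKR} for a class of data in which the outer particles move rapidly inwards. Andr\'easson and Rein \cite{AR1} recall the first question as an open problem and answer it for a related class. They later treated data close to those of Oppenheimer and Snyder \cite{AR2}. In the perturbative regime, Velozo Ruiz proved the asymptotic stability of the Schwarzschild metric in spherical symmetry for massless particles \cite{V1}, and decay for massive Vlasov fields on a fixed Schwarzschild background in the absence of bound orbits \cite{V2}. Recently Eo \cite{E} proved phase mixing on long time intervals for small data supported on bound orbits. These perturbative results give pointwise decay rates. We obtain no rate, and the matter decays in an energy norm only. On the other hand we assume nothing on the size of the data or on the direction of motion of the particles.

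Our main tool is a Morawetz type estimate for the Einstein equations themselves. It starts from the conservation law for the radial momentum. The static form of this law underlies the no-hair theorem of Bekenstein \cite{B} and the no-short-hair theorem of N\'u\~nez, Quevedo and Sudarsky \cite{NQS}. In advanced coordinates the terms which are quadratic in the matter cancel, but the remaining ones have no sign. We correct them by a second multiplier, which depends on the Hawking mass and makes a logarithm of $1-2m/r$ appear in the energy. A radial multiplier is also combined with a solution-dependent one by Ghanem and H\"afner \cite{GH}, for small Yang-Mills fields on a fixed Schwarzschild metric. Near the horizon our estimate plays the role of the red-shift estimate of Dafermos and Rodnianski \cite{DRo2}. Away from it, the sign of the bulk term is that of a function $\Gamma$ which compares gravity with the centrifugal force. For collisionless matter, the inequality $\Gamma>0$ is one of the conditions imposed on the data in \cite{AKR}.

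Both multipliers vanish outside a ball, and this cut-off produces no error term. For this reason the atmosphere outside the ball, however heavy, does not enter the argument.

\subsection{The exterior of a spherically symmetric black hole}

Let $\gamma$ be the metric of the unit sphere.

\begin{definition}\label{def}
A \emph{black hole exterior} is a smooth metric
\[
g=-\Omega^2du\,dv+r^2\gamma\quad\text{on }\cD\times S^2,\qquad \cD=[u_0,u_H]\times[v_0,v_\infty),
\]
where $\Omega$, $r$ are positive functions on $\cD$, $\nu:=\pa_ur<0$, and
\[
\lim_{v\to v_\infty}r(u,v)=\infty\quad\text{for }u_0\le u<u_H,\qquad r_+:=\sup_v r(u_H,v)<\infty .
\]
\end{definition}

The ray $u=u_H$ is the event horizon, and an index $H$ denotes restriction to it. Since $\nu<0$, we can use $(v,r)$ as coordinates. Then
\begin{equation}\label{metric}
g=-ab^2dv^2+2b\,dv\,dr+r^2\gamma,\qquad b=-\frac{\Omega^2}{2\nu},\qquad a=1-\frac{2m}{r},
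\end{equation}
where $m$ is the Hawking mass. The Schwarzschild metric of mass $M$ corresponds to $b=1$, $m=M$. From now on $\pa_v$ is taken at fixed $r$. A dot denotes the $v$-derivative along the outgoing rays $u=\mathrm{const}$, so that $\dot r=ab/2$. A sphere is trapped if $a<0$ and marginally trapped if $a=0$.

\subsection{The Einstein equations and the matter}

The null vector fields
\[
e_-=-\pa_r,\qquad e_+=\frac1b\,\pa_v+\frac a2\,\pa_r
\]
are future directed and satisfy $g(e_-,e_+)=-1$. We write the components of the energy-momentum tensor $T$, which is the Einstein tensor divided by $8\pi$, as
\[
\alpha=T(e_-,e_-),\qquad \beta=T(e_+,e_+),\qquad \sigma=T(e_-,e_+),\qquad T|_{S^2}=q\,r^2\gamma .
\]
These functions and the form $b\,dv$ do not change when $v$ is reparametrized. The Einstein equations \cite[(1)--(4)]{D} become
\begin{gather}
\pa_r\log b=4\pi r\alpha,\qquad \pa_rm=4\pi r^2\Big(\sigma+\frac a2\alpha\Big),\label{Er}\\
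\pa_vm=4\pi r^2b\Big(\beta-\frac{a^2}4\alpha\Big),\label{Ev}\\
(\Omega^{-2}\dot r)^{\textstyle\cdot}=-4\pi r\,\Omega^{-2}b^2\beta .\label{Ray}
\end{gather}
They imply
\begin{equation}\label{dots}
\dot m=4\pi r^2b\Big(\beta+\frac a2\sigma\Big),\qquad
\frac{\dot\nu}{\nu}=\frac12\pa_r(ab)=b\Big(\frac m{r^2}-4\pi r\sigma\Big).
\end{equation}

Let $\theta:(0,\infty)\to[0,2]$ be continuous. Our only assumption on the matter is
\begin{equation}\label{matter}
\alpha,\ \beta,\ \sigma\ge0,\qquad p:=\sqrt{\alpha\beta}-\sigma\ge0,\qquad q\le\theta(r)\,\sigma+p .
\end{equation}
Here $p$ is the infimum of $T(e,e)$ over the unit spacelike radial vectors $e$, and $p+2\sigma$ is the infimum over the unit timelike radial vectors. Hence \eqref{matter} holds with $\theta=2$ for \emph{any} matter which satisfies the dominant energy condition and has non-negative radial pressure. If moreover the trace of $T$ is non-positive, as in kinetic theory, then $q\le\sigma$ and we can take $\theta=1$. For a perfect fluid whose pressure lies between zero and the energy density, $q=p$ and we can take $\theta=0$.

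By \eqref{Ray}, an outgoing ray on which $r$ is unbounded has $a>0$. Thus \eqref{matter} implies
\begin{equation}\label{signs}
a\ge0,\qquad \pa_rb\ge0,\qquad \pa_rm\ge0,\qquad \dot m\ge0\qquad\text{on }\cD .
\end{equation}
In particular $r_H$ increases to $r_+$, and $m_H\le r_+/2$ increases to a finite limit. We call
\[
M=\lim_{v\to v_\infty}m_H(v)
\]
the \emph{final mass of the black hole}.

For the statement on the apparent horizon, and only there, we need to go beyond $\cD$.

\begin{definition}\label{defext}
A \emph{regular extension} of $\cD$ is a smooth extension of the metric, with $\nu<0$ and \eqref{matter}, to a relatively open subset $\cQ\supset\cD$ of $[u_0,u_1)\times[v_0,v_\infty)$, $u_1>u_H$, with the following properties.
\begin{enumerate}
\item If $(u,v)\in\cQ$, then $[u_0,u]\times[v_0,v]\subset\cQ$.
\item If $u'<u$, $v'<v$, and $[u',u]\times[v',v]\setminus\{(u,v)\}$ is a subset of $\cQ$ on which $a\ge0$, then $(u,v)\in\cQ$.
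\end{enumerate}
\end{definition}

The second property is the extension principle of \cite[Section 4]{D}.

\subsection{The initial data for the Einstein-Vlasov system}\label{secdata}

A collisionless gas of particles of unit mass is described by a function $F\ge0$ of the future unit timelike vectors $\xi$, which is constant along geodesics. Its energy-momentum tensor is
\[
T(X,Y)=\int g(X,\xi)\,g(Y,\xi)\,F\,d\xi ,
\]
where $d\xi$ is the induced measure on the unit hyperboloid. We call the initial data \emph{admissible} if they are smooth, spherically symmetric and asymptotically flat on $\R^3$, if $F$ has compact support, and if $\nu<0$. The angular momentum $\ell$ of a particle is conserved. We fix $L\ge0$ such that $\ell\le L$ on the support of $F$.

We say that the maximal future development \emph{contains a black hole} if it is not contained in the closure of the past of null infinity. A single trapped or marginally trapped sphere is sufficient for this. We use the following known result, see \cite[Theorem 1]{DR1} and \cite[Sections 2--5 and Theorem 2]{D}.

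\begin{proposition}[Dafermos, Dafermos-Rendall]\label{known}
Suppose that the development of admissible data contains a black hole. Then its quotient by $SO(3)$ contains a black hole exterior $\cD$, in which $u=u_H$ is a final segment of the event horizon, and a regular extension of $\cD$. The Hawking mass is bounded in the past of null infinity.
\end{proposition}

Put $y_\pm=-g(\xi,e_\pm)$. Then $2y_-y_+=1+\ell^2/r^2$, and $\alpha$, $\beta$, $\sigma$, $q$ are the integrals of $y_-^2$, $y_+^2$, $y_-y_+$, $\ell^2/(2r^2)$ against $F\,d\xi$. The Cauchy-Schwarz inequality gives $p\ge0$. Therefore \eqref{matter} holds with
\begin{equation}\label{thetaV}
\theta(r)=\frac{L^2}{L^2+r^2}.
\end{equation}

\subsection{Static solutions}

We define
\begin{equation}\label{Gamma}
\Gamma(r,m)=\frac mr-\theta(r)\Big(1-\frac{2m}r\Big)=\frac12-\Big(\frac12+\theta\Big)a,
\end{equation}
and, for $M>0$,
\[
R_*=\inf\{r\ge2M:\ \Gamma(r,M)<0\}\in[5M/2,\infty].
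\]
The constants $\theta=2,\,1,\,0$ give $R_*=5M/2,\,3M,\,\infty$. For \eqref{thetaV}, $\Gamma(r,M)$ has the sign of $Mr^2-L^2r+3ML^2$, so that
\begin{equation}\label{RV}
R_*=\begin{cases}\infty&\text{if }L^2\le12M^2,\\[1mm]
\dfrac{6M}{1+\sqrt{1-12M^2/L^2}}\in(3M,6M)&\text{if }L^2>12M^2.\end{cases}
\end{equation}
In the second case $R_*$ is the radius of the unstable circular orbit of angular momentum $L$ in the Schwarzschild metric. The next theorem shows that convergence can fail immediately beyond $R_*$.

\begin{theorem}\label{thstatic}
Let $M>0$.
\begin{enumerate}
\item Let $L^2>12M^2$ and $R>R_*$, with $R_*$ as in \eqref{RV}. There are admissible data with $\ell\le L$ whose development contains a black hole of final mass $M$, such that $m(v,R)$ equals a constant larger than $M$ for all large $v$.
\item Let $R>5M/2$. There is a black hole exterior of final mass $M$, satisfying the dominant energy condition with $p=0$, which has the same property.
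\end{enumerate}
\end{theorem}

The proof is given in Appendix \ref{app}.

\subsection{Main results}

We first state the result for general matter.

\begin{theorem}\label{thmain}
For every black hole exterior satisfying \eqref{matter} we have
\begin{equation}\label{radius}
r_+=2M,\qquad \int_{v_0}^{v_\infty}b_H\,dv=\infty .
\end{equation}
Normalize $v$ by $b_H=1$, so that $v_\infty=\infty$. Then the following holds.
\begin{enumerate}
\item For every $R\in(2M,R_*)$ the local energy decays and the metric converges to the Schwarzschild metric, up to and including the event horizon:
\begin{equation}\label{conv}
\lim_{v\to\infty}\Big(\int_{r_H(v)}^R(\alpha+\sigma)\,dr+\sup_{r_H(v)\le r\le R}\big(|b-1|+|m-M|\big)\Big)=0 .
\end{equation}
\item If $R>2M$ and $\Gamma(\cdot,M)>0$ on $[2M,R]$, then for large $v_1$
\begin{equation}\label{iled}
\int_{v_1}^\infty\int_{r_H(v)}^R(\alpha+\beta+\sigma)\,dr\,dv<\infty .
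\end{equation}
\item If $R_*=\infty$ and $m$ is bounded, then
\begin{equation}\label{global}
\lim_{v\to\infty}\ \sup_{r\ge r_H(v)}\Big(|b-1|+\Big|a-\Big(1-\frac{2M}r\Big)\Big|\Big)=0 .
\end{equation}
\item The generators of the event horizon are future complete, and its final surface gravity is that of the Schwarzschild metric, in the sense that
\begin{equation}\label{redshift}
\lim_{v\to\infty}\frac{\log(-\nu_H(v))}{v}=\frac1{4M}.
\end{equation}
\item Every regular extension contains trapped spheres. For large $v$, the ingoing ray at $v$ contains a first marginally trapped sphere $(u_A(v),v)$. As $v\to\infty$ we have $u_A(v)\to u_H$ and $r(u_A(v),v)\to2M$.
\end{enumerate}
\end{theorem}

The first identity in \eqref{radius} and part (5) answer the two questions of \cite[Section 6]{D} for all matter with non-negative radial pressure satisfying the dominant energy condition. For the Cauchy problem we obtain:

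\begin{theorem}\label{thvlasov}
Consider admissible data for the Einstein-Vlasov system, of any size, whose development contains a black hole. Then Theorem \ref{thmain} applies, with $R_*$ given by \eqref{RV}. In particular:
\begin{enumerate}
\item We have $r_+=2M$, and \eqref{conv} holds for every $R\in(2M,R_*)$. This range always includes $R=3M$.
\item If $L^2\le12M^2$, the metric converges to the Schwarzschild metric in the entire exterior, in the sense of \eqref{global}. This is the case if the data have an outermost marginally trapped sphere of radius at least $L/\sqrt3$.
\item No Cauchy horizon with positive area radius emanates from timelike infinity.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item By Theorem \ref{thstatic}, the radius \eqref{RV}, the constant $12$ and the radius $5M/2$ cannot be improved.
\item The assumption $p\ge0$ cannot be dropped. The charged Reissner-Nordstr\"om metrics satisfy the dominant energy condition but violate \eqref{conv}, and the extremal one has no trapped sphere.
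\item The existence of a black hole is a hypothesis. We do not exclude a Cauchy horizon emanating from the centre of symmetry, so we prove neither weak nor strong cosmic censorship.
\end{enumerate}
\end{remark}

Below, $c$ and $C$ are positive constants which may depend on the solution and on the radii we fix, but not on $v$.

\section{Proof of the Morawetz estimate}\label{secmor}

In this section we fix $0<r_0<R$ and an outgoing ray $r=r_1(v)$ with $r_0\le r_1(v)<R$. We suppose that, for $v$ in some interval, the metric is defined on $r_1(v)\le r\le R$ and satisfies \eqref{matter} and $a\ge0$ there.

\subsection{The radial multiplier}

Let
\[
P=\frac a2\,\alpha-\sigma .
\]

\begin{lemma}
We have
\begin{equation}\label{mom}
\pa_v(r^2\alpha)+\pa_r(r^2bP)=b\,(2rq-m\alpha).
\end{equation}
\end{lemma}

\begin{proof}
Since $\nabla v=-e_-/b$ and $\nabla r=e_+-\frac a2e_-$,
\[
T^v{}_r=\frac\alpha b,\qquad T^r{}_r=P,\qquad T^{vv}=\frac\alpha{b^2},\qquad T^{vr}=\frac Pb .
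\]
The volume density of \eqref{metric} is $br^2$. The $r$-component of $\operatorname{div}T=0$ therefore says that the left hand side of \eqref{mom}, divided by $br^2$, equals
\[
\frac12T^{ij}\pa_rg_{ij}
=-\frac{\pa_r(ab^2)}{2b^2}\,\alpha+\frac{\pa_rb}b\,P+\frac{2q}r
=\Big(\frac{\pa_rm}r-\frac m{r^2}\Big)\alpha-\Big(\sigma+\frac a2\alpha\Big)\pa_r\log b+\frac{2q}r .
\]
By \eqref{Er}, the terms containing $\pa_rm$ and $\pa_r\log b$ cancel.
\end{proof}

Let $f(r)$ be a $C^1$ function with $f(R)=0$. We multiply \eqref{mom} by $f$ and integrate. Since $\dot r_1=ab/2$, the boundary terms containing $\alpha$ cancel, and
\begin{equation}\label{first}
\frac d{dv}\int_{r_1}^Rr^2f\alpha\,dr=-(r^2bf\sigma)\big|_{r_1}-\int_{r_1}^Rr^2b\Big[-f'P+\frac fr\Big(\frac mr\alpha-2q\Big)\Big]dr .
\end{equation}

\subsection{A multiplier depending on the mass}

Let $K(r,m)$ be a function such that $K$ and $\pa_mK$ are continuous, and $K\ge0$ for $2m\le r$. By \eqref{Ev} and $\dot r_1\ge0$,
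\begin{equation}\label{second}
\frac d{dv}\int_{r_1}^RK(r,m)\,dr\le4\pi\int_{r_1}^Rr^2b\;\pa_mK\Big(\beta-\frac{a^2}4\alpha\Big)dr .
\end{equation}

\subsection{Choice of $f$ and $K$}

We fix an integer $n\ge10R/r_0$. On $[r_0,R)$ we put
\[
f=(R-r)^n,\qquad W=-f'+\frac{2\theta f}r,\qquad \tau=\frac f{rW}.
\]
Since $rW/f\ge nr_0/R$, we have
\begin{equation}\label{W}
W\ge\frac{10f}r,\qquad 0<\tau\le\frac1{10}.
\end{equation}
We choose
\[
K(r,m)=\frac{rW(r)}2\int_0^{1-2m/r}\frac{ds}{\max(s,\tau(r))},\qquad K(R,m)=0 .
\]
With $A=\max(a,\tau)$ we have
\begin{equation}\label{Km}
\pa_mK=-\frac WA,\qquad |\pa_mK|\le\frac{rW^2}f\le C(R-r)^{n-2}.
\end{equation}
Thus $K$ has the properties required in \eqref{second}. Our energy is
\begin{equation}\label{energy}
\cE(v)=\int_{r_1(v)}^R\big(4\pi r^2f\alpha+K(r,m)\big)\,dr .
\end{equation}
It is a $C^1$ function of $v$, and both terms of the integrand are non-negative.

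\subsection{Estimate of the bulk term}

Let $\Gamma_0=\min(\Gamma,1/4)$, evaluated on the solution, and
\[
\cB=\frac WA\Big(\sqrt\beta-\frac A2\sqrt\alpha\Big)^2+\frac fr\,\Gamma_0\,\alpha .
\]

\begin{proposition}[Morawetz estimate]\label{propmor}
We have
\begin{equation}\label{mor}
\frac{d\cE}{dv}+4\pi(r^2bf\sigma)\big|_{r_1}+4\pi\int_{r_1}^Rr^2b\,\cB\,dr\le0 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{first}, \eqref{second} and \eqref{Km}, it suffices to show that $D\ge\cB$, where
\[
D=-f'P+\frac fr\Big(\frac mr\alpha-2q\Big)+\frac WA\Big(\beta-\frac{a^2}4\alpha\Big).
\]
We insert $q\le\theta\sigma+p$ and $\sigma=\frac a2\alpha-P$. This gives
\[
D\ge\frac WA\Big(AP+\beta-\frac{a^2}4\alpha\Big)+\frac fr\,\Gamma\alpha-\frac{2f}r\,p .
\]
Expanding the square, one checks that
\[
AP+\beta-\frac{a^2}4\alpha=\Big(\sqrt\beta-\frac A2\sqrt\alpha\Big)^2+Ap-\frac{(A-a)^2}4\,\alpha .
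\]
The terms containing $p$ add up to $(W-2f/r)\,p$, which is non-negative by \eqref{W}. Since $W\tau=f/r$, we are left with
\[
D\ge\frac WA\Big(\sqrt\beta-\frac A2\sqrt\alpha\Big)^2+\frac fr\Big[\Gamma-\frac14\Big(1-\frac a\tau\Big)_+^2\Big]\alpha .
\]
If $a\ge\tau$, the bracket equals $\Gamma$. If $0\le a<\tau$, then $\theta\le2$ and \eqref{W} give
\[
\Gamma\ge\frac12-\frac52\,a\ge\frac12-\frac a{4\tau},
\]
so the bracket is at least $\frac12-\frac a{4\tau}-\frac14(1-\frac a\tau)=\frac14$. In both cases it is at least $\Gamma_0$.
\end{proof}

We record two facts about $\cB$. By \eqref{Gamma},
\begin{equation}\label{near}
\Gamma_0=\frac14\qquad\text{where }0\le a\le\frac1{10}.
\end{equation}
Where $m\ge0$ we have $A\le1$, hence $W/A\ge f/r$ and $\beta\le2(\sqrt\beta-\frac A2\sqrt\alpha)^2+\frac12\alpha$. At such points, for every $\kappa\in[0,1]$,
\begin{equation}\label{coer}
\cB\ge\frac fr\Big[\frac\kappa2(\alpha+\beta)+(\Gamma_0-\kappa)\,\alpha\Big].
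\end{equation}

\section{The proof of local energy decay on $v=\mathrm{constant}$ hypersurfaces}\label{secdecay}

We now consider a black hole exterior satisfying \eqref{matter}. Throughout this section the inner boundary in Proposition \ref{propmor} is $r_1=r_H$. Since $r(u_0,v)\to\infty$, the proposition applies for any $R>r_+$ as soon as $v$ is large.

\subsection{The final radius of the event horizon}

Let
\[
R_0=\frac{21}{20}\,r_+,\qquad R_1=\frac{r_++R_0}2 .
\]

\begin{proposition}\label{prophor}
The identities \eqref{radius} hold. With the normalization $b_H=1$ we have, for large $v$,
\begin{equation}\label{inner}
\Gamma_0=\frac14,\qquad 1\le b\le C\qquad\text{for }r_H(v)\le r\le R_1,
\end{equation}
and moreover
\begin{equation}\label{flux}
\int^\infty\sigma_H\,dv<\infty .
\end{equation}
\end{proposition}

\begin{proof}
We use \eqref{mor} with $R=R_0$ and $r_0=\frac{19}{20}R_0<r_+$, for $v$ so large that $r_H\ge r_0$. By \eqref{signs}, $m_H(v_0)\le m\le R_0/2$ in this region. Hence $a$ and $\Gamma_0$ are bounded there.

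Let $s(v)$ be the smallest $r\in[r_H,R_0]$ at which $a\le1/20$, and $s(v)=R_0$ if there is none. For $s<r\le R_0$ the monotonicity of $m$ gives
\[
\frac{2m(v,r)}r\ge\frac{19}{20}\,\frac sr\ge\Big(\frac{19}{20}\Big)^2>\frac9{10},
\]
so $\cB\ge0$ there by \eqref{near}. On $[r_H,s)$ we have $a>1/20$, and \eqref{Er} gives $\alpha\le C\pa_rm$. It follows that $\int_{r_H}^s\alpha\,dr\le C$, and then that $b\le Cb_H$ on $[r_H,s]$. Thus \eqref{mor} and \eqref{Er} yield
\begin{equation}\label{rough}
\frac{d\cE}{dv}\le Cb_H,\qquad \log\frac{b(v,R_1)}{b_H(v)}=4\pi\int_{r_H}^{R_1}r\alpha\,dr\le C\cE(v).
\end{equation}

Suppose that $\int b_H\,dv<\infty$. Then $\cE$ is bounded, and so $\int b(v,R_1)\,dv<\infty$. As long as an outgoing ray stays in $r\le R_1$, it satisfies $\dot r\le Cb(v,R_1)$. The ray which starts from $r=(r_++R_1)/2$ at a sufficiently late time therefore never reaches $r=R_1$. This ray has $u<u_H$, which contradicts Definition \ref{def}.

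Hence $\int b_H\,dv=\infty$, and we normalize $b_H=1$. Now $a_H=2\dot r_H$ is integrable on a half line and tends to $1-2M/r_+$. This proves $r_+=2M$. For large $v$ we then have $s(v)=r_H(v)$, so $\Gamma_0=1/4$ on $[r_H,R_0]$. Integrating \eqref{mor} shows that $\cE$ is bounded and that \eqref{flux} holds. The bound on $b$ follows from \eqref{rough}.
\end{proof}

From now on $b_H=1$, so $b\ge1$ on $\cD$. We put
\[
\delta(v)=M-m_H(v),
\]
which decreases to $0$. In the rest of this section we take $r_0=M$, and $v$ so large that $r_H\ge M$ and $m_H\ge0$. Then $0\le a\le1$. We will use
\begin{equation}\label{Gm}
\Gamma(r,m)=\Gamma(r,M)+\frac{1+2\theta}r\,(m-M),\qquad m-M\ge-\delta,
\end{equation}
and the following consequences of \eqref{matter}, \eqref{Er} and \eqref{Ev}, valid for bounded $r$:
\begin{equation}\label{dom}
\sigma+|P|+\max(q,0)+\pa_rm+b^{-1}|\pa_vm|\le C(\alpha+\beta).
\end{equation}

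\subsection{Integrated decay}

Suppose that $\Gamma(\cdot,M)>0$ on $[2M,R]$. The same holds on $[M,R']$ for some $R'>R$. By \eqref{Gm} there is $\kappa>0$ such that $\Gamma_0\ge\kappa$ on $[r_H,R']$ for large $v$. We integrate \eqref{mor}, with outer radius $R'$, and use \eqref{coer}, \eqref{dom} and $\cE\ge0$. This proves \eqref{iled}.

\subsection{Decay on unit time intervals}\label{secunit}

We now fix $R\in(R_1,R_*)$. We only know that $\Gamma(r,M)\ge0$ for $r\le R$. Equality does occur, for instance at $r=6M$ when $L^2=12M^2$. The bulk term may then be negative where $m<M$. We will use that this set carries little mass. Let
\[
Z(v)=\int_{r_H}^Rbf\,(\alpha+\beta)\,dr,\qquad \cE_\infty=\int_{2M}^RK(r,M)\,dr .
\]

\begin{lemma}\label{lemZ}
For large $v$ we have
\begin{align}
\frac{d\cE}{dv}&\le-c\min(Z,Z^2)+C\delta^2,\label{Z1}\\
|\cE-\cE_\infty|&\le C\big(Z+\sqrt Z\big)+o(1).\label{Z2}
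\end{align}
\end{lemma}

\begin{proof}
Let $\eta_0=(R_1-2M)/4$ and $0\le\eta\le\eta_0$. The constants below do not depend on $\eta$. For fixed $v$, the set
\[
I=\{r\in[R_1,R]:\ m(v,r)\le M+\eta\}
\]
is either empty or an interval starting at $R_1$. On $I$ we have $a\ge2\eta_0/R_1$, hence $\alpha\le C\pa_rm$. By \eqref{Er}, \eqref{inner} and \eqref{Gm},
\[
\int_I\alpha\,dr\le C(\eta+\delta),\qquad b\le C\quad\text{and}\quad\Gamma_0\ge-C\delta\quad\text{on }I .
\]
On $[r_H,R]\setminus I$ we have $\Gamma_0\ge\eta/R$, again by \eqref{inner} and \eqref{Gm}. We insert \eqref{coer} with $\kappa=\eta/R$ into \eqref{mor} and obtain
\[
\frac{d\cE}{dv}\le-c\eta Z+C(\eta^2+\delta^2).
\]
We choose $\eta=c_1\min(1,Z(v))$, with $c_1\in(0,\eta_0]$ so small that $C\eta^2\le\frac c2\eta Z$. This gives \eqref{Z1}.

For \eqref{Z2}, note that the first term of \eqref{energy} contributes at most $CZ$, and that $\int_{r_H}^RK(r,m_H)\,dr\to\cE_\infty$. By \eqref{Km}, an integration by parts and the Cauchy-Schwarz inequality,
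\begin{align*}
\int_{r_H}^R|K(r,m)-K(r,m_H)|\,dr&\le C\int_{r_H}^R(R-r)^{n-1}\pa_rm\,dr\\
&\le C\Big(\int_{r_H}^Rf\,\pa_rm\,dr\Big)^{1/2}\Big(\int_{r_H}^R\pa_rm\,dr\Big)^{1/2}.
\end{align*}
This is at most $C\sqrt Z$, by \eqref{dom} and $0\le m\le R/2$.
\end{proof}

\begin{proposition}\label{propZ}
We have $\displaystyle\lim_{v\to\infty}\int_{v-1}^vZ(v')\,dv'=0$.
\end{proposition}

\begin{proof}
Let $\eps>0$. By Lemma \ref{lemZ} there are $c_\eps>0$ and $v_\eps$ such that
\[
v\ge v_\eps\ \text{ and }\ |\cE(v)-\cE_\infty|\ge\eps\qquad\Longrightarrow\qquad\frac{d\cE}{dv}(v)\le-c_\eps .
\]
If $\cE\le\cE_\infty-\eps$ at some $v\ge v_\eps$, then $\cE$ tends to $-\infty$, which is impossible. The implication also shows that $\cE$ enters the set $\cE\le\cE_\infty+\eps$ and stays there. Hence $\cE\to\cE_\infty$. Integrating \eqref{Z1}, we see that $J(v)=\int_{v-1}^v\min(Z,Z^2)\,dv'$ tends to $0$. Finally $\int_{v-1}^vZ\,dv'\le J+\sqrt J$.
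\end{proof}

\subsection{Local energy decay}

Let $2M<R'<R_*$, and take the radius $R$ of Section \ref{secunit} larger than $R'$. Let $\chi\ge0$ be smooth, equal to $1$ for $r\le R'$ and to $0$ near $R$. We put
\[
N(v)=\int_{r_H}^R\chi\,(r^2\alpha+\pa_rm)\,dr=\int_{r_H}^Rr^2\chi\,\alpha\,dr-m_H-\int_{R'}^R\chi'm\,dr .
\]
By \eqref{dom} we have $N\le CZ$. We differentiate the last expression, using \eqref{first} with $\chi$ in place of $f$, the monotonicity of $m_H$, and \eqref{dom}. This gives $dN/dv\le CZ$. Therefore
\[
N(v)\le\int_{v-1}^vN\,dv'+C\int_{v-1}^vZ\,dv'\le C\int_{v-1}^vZ\,dv',
\]
which tends to $0$ by Proposition \ref{propZ}. In view of \eqref{Er}, $b_H=1$ and $m_H\to M$, this proves \eqref{conv} with $R'$ in place of $R$.

\subsection{Convergence far from the horizon}\label{secfar}

Suppose that $R_*=\infty$ and $m\le\overline M$. By \eqref{Er}, $\pa_r\log b\le2\pa_rm/(r-2m)$. For $r\ge R>2\overline M$ and large $v$ we get
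\[
0\le\log\frac{b(v,r)}{b(v,R)}\le\frac{2\overline M}{R-2\overline M},\qquad\frac{|m-M|}r\le\frac{\overline M}R .
\]
We apply \eqref{conv} on $r\le R$ and then let $R\to\infty$. This proves \eqref{global}.

\section{The red-shift and the trapped spheres near the horizon}

\subsection{The surface gravity}

On the event horizon \eqref{dots} reads
\[
\frac d{dv}\log(-\nu_H)=\frac{m_H}{r_H^2}-4\pi r_H\sigma_H .
\]
The first term tends to $1/(4M)$, and the second is integrable by \eqref{flux}. This proves \eqref{redshift}. An affine parameter of the generators is $\int\Omega_H^2\,dv=2\int(-\nu_H)\,dv$, which is therefore unbounded.

\subsection{Existence of trapped spheres}

Let $\cQ$ be a regular extension of $\cD$.

\begin{lemma}\label{lemrect}
Let $(u_2,v_2)\in\cQ$ with $u_2>u_H$, and let $\mathcal R=[u_H,u_2]\times[v_2,v_3]$. If $a\ge0$ on $\mathcal R\cap\cQ$, then $\mathcal R\subset\cQ$.
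\end{lemma}

\begin{proof}
The two past sides of $\mathcal R$ lie in $\cQ$. If the compact set $\mathcal R\setminus\cQ$ were not empty, a point of it minimizing $u+v$ would contradict Definition \ref{defext}(2).
\end{proof}

\begin{proposition}\label{proptrap}
For every $u_2>u_H$ there is a trapped sphere in $\cQ\cap\{u\le u_2\}$.
\end{proposition}

\begin{proof}
Suppose that $a\ge0$ on $\cQ\cap\{u\le u_2\}$. Since $2M=\frac{20}{21}R_0$, we can fix $v_2$ with $2m_H(v_2)>\frac9{10}R_0$ and $r(u_0,v_2)>R_0$. After decreasing $u_2$, we have $(u_2,v_2)\in\cQ$ and $2m(u_2,v_2)>\frac9{10}R_0$. By Lemma \ref{lemrect}, $\cQ$ contains the strip
\[
\mathcal S=[u_H,u_2]\times[v_2,\infty).
\]
The inequalities \eqref{signs} hold on $\cD\cup\mathcal S$. Hence $r\ge2m>\frac9{10}R_0$ for $u\le u_2$, $v\ge v_2$. By \eqref{near}, $\cB\ge0$ in the part of this region where $r\le R_0$.

We apply \eqref{mor} with $R=R_0$ and $r_0=\frac9{10}R_0$, taking as inner boundary an arbitrary outgoing ray of $\mathcal S$. The energy at $v=v_2$ is bounded independently of the ray. On $\mathcal S$ we have $r\le2M$, so $f\ge c$. We obtain, uniformly for $(u,v)\in\mathcal S$,
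\[
-\log b(u,v)=4\pi\int_{r(u,v)}^{r_H(v)}r\alpha\,dr\le C,\qquad\int_{v_2}^v(b\sigma)(u,v')\,dv'\le C .
\]
Now \eqref{dots} gives $-\nu\ge c\,e^{c(v-v_2)}$ on $\mathcal S$. For large $v$ this contradicts
\[
\int_{u_H}^{u_2}(-\nu)(u,v)\,du=r_H(v)-r(u_2,v)\le2M .\qedhere
\]
\end{proof}

\subsection{The apparent horizon}

Let $(u',v')$ be trapped and $v>v'$. We claim that $\cQ\cap([u_H,u']\times\{v\})$ contains a point where $a\le0$. The argument is that of \cite[Lemma 1]{D}. If $(u',v)\in\cQ$, this point is trapped by \eqref{Ray}. Otherwise the set in question is $[u_H,\bar u)\times\{v\}$ with $\bar u\le u'$ and $(\bar u,v)\notin\cQ$. If $a$ were positive on it, \eqref{Ray} would give $a>0$ on $[u_H,\bar u)\times[v',v]$. By continuity and Lemma \ref{lemrect} we would get $(\bar u,v)\in\cQ$. This proves the claim.

Thus $u_A(v)$ exists and belongs to $[u_H,u']$. By Proposition \ref{proptrap}, $u_A(v)\to u_H$. For fixed $v_2$ and large $v$, \eqref{Ray} shows that $\dot r\ge0$ on $\{u_A(v)\}\times[v_2,v]$. Hence
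\[
2M\ge r(u_A(v),v)\ge r(u_A(v),v_2),
\]
and the right hand side tends to $r_H(v_2)$. Letting $v_2\to\infty$ completes the proof of Theorem \ref{thmain}. \qed

\subsection{End of the proof of Theorem \ref{thvlasov}}

By Proposition \ref{known} and \eqref{thetaV}, Theorem \ref{thmain} applies. This gives (1). It also gives the convergence in (2), because the estimates of Section \ref{secfar} hold along the whole ingoing rays, back to the initial hypersurface.

Suppose that the data have an outermost marginally trapped sphere, of radius $r_A$. Outside this sphere $r$ increases along the initial hypersurface, and the event horizon starts on or outside it. Therefore $2M\ge r_A$, and $r_A\ge L/\sqrt3$ implies $L^2\le12M^2$.

For (3) we use \cite[Theorem 1.5]{DR2}. It concerns the developments of Section \ref{secdata} which contain a black hole. In that theorem $\mathcal{CH}^+$ denotes the null segment of the future boundary which emanates from timelike infinity, and at whose interior points $r$ has a non-zero limit. The theorem states that $\mathcal{CH}^+$ is empty if, for some $k>0$, some late $v_1$ and all $v\ge v_1$,
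\[
a_H(v)\ge0,\qquad-\nu_H(v)\ge\exp\Big(k\int_{v_1}^v\frac{\Omega_H^2}{-\nu_H}\,dv'\Big)
\]
in regular null coordinates. In our normalization the integrand equals $2b_H=2$. By \eqref{signs} and \eqref{redshift}, the condition holds with any $k\in(0,1/(8M))$ after a constant rescaling of $u$. \qed

\appendix

\section{Proof of Theorem \ref{thstatic}}\label{app}

A static metric $-e^{2\mu}dt^2+a^{-1}dr^2+r^2\gamma$ with energy density $\rho$ and pressures $p$, $q$ solves the Einstein equations if
\begin{equation}\label{static}
m'=4\pi r^2\rho,\qquad\mu'=\frac{m+4\pi r^3p}{r(r-2m)},\qquad p'=-(\rho+p)\mu'+\frac2r(q-p).
\end{equation}
Suppose that the matter is supported in a compact subset of $r>2M$, that $m=M$ below it, and that $a>0$ for $r>2M$. Then the metric extends across the future horizon $r=2M$ and defines a black hole exterior of final mass $M$.

For part (2) we take $p=0$ and a smooth non-decreasing $m$, equal to $M$ for $r\le5M/2$ and to a larger constant for $r\ge R$, with $5m\le2r$ for $r\ge5M/2$. Then $q=m\rho/(2r-4m)\in[0,\rho]$, so the dominant energy condition holds. The corresponding computation for infinitely thin shells is in \cite{FHK}.

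For part (1) we construct a thin shell which is held together by its own gravity. We follow the usual method of writing $F$ as a function of the conserved quantities \cite{R}, and we cut the solution off where the matter first vanishes, as in \cite{A1,A2}. Choose $r_s\in(R_*,R)$ and $L_0\in(0,L)$ such that $\Gamma(r_s,M)<0$, where from now on $\theta=L_0^2/(L_0^2+r^2)$.

\subsection*{The Ansatz}
Let $w$ be the radial momentum in the static frame, and
\[
\omega=\sqrt{1+w^2+\ell^2/r^2},\qquad \omega_0=\sqrt{1+L_0^2/r^2}.
\]
Then
\[
\rho=\frac\pi{r^2}\iint \omega F\,dw\,d(\ell^2),\qquad p=\frac\pi{r^2}\iint\frac{w^2}\omega F\,dw\,d(\ell^2).
\]
Any function of $e^\mu\omega$ and $\ell$ solves the Vlasov equation, and this implies the last equation of \eqref{static}. Let $\phi$ be smooth and non-decreasing, zero on $(-\infty,0]$ and positive on $(0,\infty)$. Let $\psi\in C_0^\infty((0,1))$ be non-negative and not identically zero. For small $\eps>0$ we put
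\[
F=\eps^{-5/2}\,\phi\Big(-\frac{\mu+\log \omega}\eps\Big)\,\psi\Big(\frac{\ell^2-L_0^2}\eps\Big),
\]
so that $\ell\le L$ on the support. We rescale by
\[
r=r_s+\eps s,\qquad\mu+\log \omega_0=-\eps Y,\qquad w=\sqrt\eps\,z,\qquad\ell^2=L_0^2+\eps\lambda .
\]
Since $(\log \omega_0)'=-\theta/r$, the first two equations of \eqref{static} become
\begin{equation}\label{ode}
\frac{dm}{ds}=G,\qquad\frac{dY}{ds}=-\frac{\Gamma(r,m)+\Pi}{r-2m},
\end{equation}
where
\begin{gather*}
G=4\pi^2\iint \omega\,\phi(Y-S)\psi(\lambda)\,dz\,d\lambda,\qquad
\Pi=4\pi^2\iint\frac{z^2}\omega\,\phi(Y-S)\psi(\lambda)\,dz\,d\lambda,\\
S=\frac1{2\eps}\log\Big(1+\eps\,\frac{z^2+\lambda/r^2}{\omega_0^2}\Big).
\end{gather*}
The functions $G$ and $\Pi$ are smooth in $(\eps,r,Y)$ up to $\eps=0$. They vanish for $Y\le0$ and are positive for $Y>0$. We solve \eqref{ode} with $m=M$ and $Y=0$ at $s=0$. There $dY/ds>0$.

\subsection*{The limiting system}
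For $\eps=0$ we have $r=r_s$, $\omega=\omega_0$ and $S=(z^2+\lambda/r_s^2)/(2\omega_0^2)$. An integration by parts in $z$ gives $\pa_Y\Pi=G$, and $Y\mapsto\Pi$ is a homeomorphism of $[0,\infty)$. It follows from \eqref{ode} and \eqref{Gamma} that
\[
a^{-1/2}\Big(\Pi+\frac12+\Big(\frac12+\theta\Big)a\Big)
\]
is conserved. With $x=\sqrt a$ this reads
\[
\Pi=\Big(\frac12+\theta\Big)(x_0-x)(x-x_1),\qquad x_0=\sqrt{1-\frac{2M}{r_s}},\qquad x_0x_1=\frac1{1+2\theta}.
\]
Since $\Gamma<0$ at $x=x_0$, we have $0<x_1<x_0$, and $\Gamma>0$ at $x=x_1$.

As long as $Y>0$, the function $x$ decreases strictly within $(x_1,x_0)$ and $Y$ stays bounded. If $Y$ were positive for all $s>0$, then $x$, $\Pi$ and $Y$ would converge, and the limit would be an equilibrium of \eqref{ode}. This forces $Y=0$ and $x=x_1$, where however $dY/ds<0$. Hence $Y$ returns to zero at a finite $s$, with $x=x_1$ and $dY/ds<0$.

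Both zeros of $Y$ are transversal. For small $\eps>0$, the solution of \eqref{ode} therefore has $Y>0$ and $a>0$ on an interval $(0,s_\eps)$ of bounded length, and $Y<0$ just outside both ends. There $F$ vanishes, so we can continue the solution smoothly by vacuum on both sides. We obtain a static shell of positive mass, contained in $r_s\le r<R$, around a Schwarzschild black hole of mass $M$.

\subsection*{Admissible data}
In this space-time we choose a spherically symmetric spacelike hypersurface which is a static slice for $r\ge r_s$ and an ingoing Painlev\'e-Gullstrand slice for $r\le2M$. For $r\le2M$ its metric is flat, and its second fundamental form has the eigenvalues $k$, $k$, $(rk)'$, where $k^2=2m/r^3$ and $m=M$. For any function $m(r)$, data of this form solve the constraint equations with zero current and energy density $m'/(4\pi r^2)$.

We choose a smooth $\rho_0\ge0$, supported in $r<M$ and equal to a positive constant near $r=0$, with $4\pi\int\rho_0r^2dr=M$. On $r\le M$ we replace $m$ by $4\pi\int_0^r\rho_0s^2ds$ and put $F=\rho_0(r)\Phi(\vec\xi\,)$. Here $\Phi\ge0$ is a smooth radial function of the spatial momentum, supported in $|\vec\xi\,|\le L/M$ and normalized to have unit energy density. The resulting data on $\R^3$ are admissible and satisfy $\ell\le L$. They were changed only inside the black hole. By the domain of dependence property, the exterior of their development is the static solution constructed above. \qed

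\begin{thebibliography}{DRo2}

\bibitem[A1]{A1} H. Andr\'easson, \emph{On static shells and the Buchdahl inequality for the spherically symmetric Einstein-Vlasov system}, Comm. Math. Phys. 274 (2007), 409--425.

\bibitem[A2]{A2} H. Andr\'easson, \emph{Existence of steady states of the massless Einstein-Vlasov system surrounding a Schwarzschild black hole}, arXiv:2102.08170.

\bibitem[AKR]{AKR} H. Andr\'easson, M. Kunze, G. Rein, \emph{The formation of black holes in spherically symmetric gravitational collapse}, Math. Ann. 350 (2011), 683--705.

\bibitem[AR1]{AR1} H. Andr\'easson, G. Rein, \emph{The asymptotic behaviour in Schwarzschild time of Vlasov matter in spherically symmetric gravitational collapse}, Math. Proc. Cambridge Philos. Soc. 149 (2010), 173--188.

\bibitem[AR2]{AR2} H. Andr\'easson, G. Rein, \emph{Oppenheimer-Snyder type collapse for a collisionless gas}, Comm. Math. Phys. 406 (2025), arXiv:2410.06701.

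\bibitem[B]{B} J. D. Bekenstein, \emph{Novel ``no-scalar-hair'' theorem for black holes}, Phys. Rev. D 51 (1995), R6608--R6611.

\bibitem[C]{C} D. Christodoulou, \emph{A mathematical theory of gravitational collapse}, Comm. Math. Phys. 109 (1987), 613--647.

\bibitem[D]{D} M. Dafermos, \emph{Spherically symmetric spacetimes with a trapped surface}, Classical Quantum Gravity 22 (2005), 2221--2232. Numbering as in arXiv:gr-qc/0403032.

\bibitem[DR1]{DR1} M. Dafermos, A. D. Rendall, \emph{An extension principle for the Einstein-Vlasov system in spherical symmetry}, Ann. Henri Poincar\'e 6 (2005), 1137--1155. Numbering as in arXiv:gr-qc/0411075.

\bibitem[DR2]{DR2} M. Dafermos, A. D. Rendall, \emph{Strong cosmic censorship for surface-symmetric cosmological spacetimes with collisionless matter}, Comm. Pure Appl. Math. 69 (2016), 815--908. Numbering as in arXiv:gr-qc/0701034.

\bibitem[DRo1]{DRo1} M. Dafermos, I. Rodnianski, \emph{A proof of Price's law for the collapse of a self-gravitating scalar field}, Invent. Math. 162 (2005), 381--457.

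\bibitem[DRo2]{DRo2} M. Dafermos, I. Rodnianski, \emph{The red-shift effect and radiation decay on black hole spacetimes}, Comm. Pure Appl. Math. 62 (2009), 859--919.

\bibitem[E]{E} S. Eo, \emph{Nonlinear phase mixing in Einstein-Vlasov system near Schwarzschild spacetime}, arXiv:2609.13394.

\bibitem[FHK]{FHK} J. Frauendiener, C. Hoenselaers, W. Konrad, \emph{A shell around a black hole}, Classical Quantum Gravity 7 (1990), 585--587.

\bibitem[GH]{GH} S. Ghanem, D. H\"afner, \emph{The decay of the $SU(2)$ Yang-Mills fields on the Schwarzschild black hole for spherically symmetric small energy initial data}, arXiv:1604.04477.

\bibitem[J]{J} F. E. Jabiri, \emph{Static spherically symmetric Einstein-Vlasov bifurcations of the Schwarzschild spacetime}, arXiv:2001.08645.

\bibitem[NQS]{NQS} D. N\'u\~nez, H. Quevedo, D. Sudarsky, \emph{Black holes have no short hair}, Phys. Rev. Lett. 76 (1996), 571--574.

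\bibitem[R]{R} G. Rein, \emph{Static solutions of the spherically symmetric Vlasov-Einstein system}, Math. Proc. Cambridge Philos. Soc. 115 (1994), 559--570.

\bibitem[V1]{V1} R. Velozo Ruiz, \emph{Linear and non-linear collisionless many-particle systems}, PhD thesis, University of Cambridge, 2022.

\bibitem[V2]{V2} R. Velozo Ruiz, \emph{Decay properties for massive Vlasov fields on Schwarzschild spacetime}, arXiv:2411.05124.

\bibitem[W1]{W1} C. Williams, \emph{Asymptotic behavior of spherically symmetric marginally trapped tubes}, Ann. Henri Poincar\'e 9 (2008), 1029--1067.

\bibitem[W2]{W2} C. Williams, \emph{A black hole with no marginally trapped tube asymptotic to its event horizon}, arXiv:1005.5401.

\end{thebibliography}

\end{document}
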